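\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,mathrsfs,bm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\du}{\mathscr{D}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\bm{a}}
\newcommand{\bb}{\bm{b}}
\newcommand{\hL}{\widehat{L}}
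\newcommand{\hM}{\widehat{M}}
\newcommand{\Mu}{\mathbf{M}^{\uparrow}}
\newcommand{\Md}{\mathbf{M}^{\downarrow}}
\newcommand{\Rn}{R^{\mathrm{norm}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}

\begin{document}
\title[Monoidal equivalences and quantum affine algebras]{Monoidal equivalences, quantum affine algebras and quantum Grothendieck ring isomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hernandez--Leclerc categories of two quantum affine algebras are monoidally equivalent if and only if the algebras have the same unfolded simply-laced Dynkin diagram. In that case the whole categories of finite-dimensional modules are monoidally equivalent as well. This applies for instance to the types $\mathrm{B}_n^{(1)}$ and $\mathrm{A}_{2n-1}^{(1)}$. The equivalences lift the quantum Grothendieck ring isomorphisms of Hernandez--Oya and Fujita--Hernandez--Oh--Oya. In untwisted types they exist for all quantum parameters that are not roots of unity, so the monoidal category does not depend on the parameter. The proof rests on a presentation of the Hopf algebra of matrix coefficients by $RTT$ relations.
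\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Representations of quantum affine algebras of different Dynkin types have been related to one another through cluster algebras, quiver Hecke algebras and Coulomb branches. Many of these relations take the form of an isomorphism of Grothendieck rings. In this paper we show that such isomorphisms come from equivalences of monoidal categories.

Let $U'_q(\g)$ be a quantum affine algebra over $\C$. We assume that $q$ is not a root of unity, and that $q$ is transcendental if $\g$ is twisted. Let $\cC_\g$ be the category of its finite-dimensional modules of type $1$, and let $\cC^0_\g\subset\cC_\g$ be the Hernandez--Leclerc category \cite{HL10}. Unfolding attaches a simply-laced Dynkin diagram $\Delta_\g$ to $\g$:
\[
\begin{array}{c|c|c|c|c|c}
\g&\mathrm{X}_N^{(r)}\ (\mathrm{X}=\mathrm{A},\mathrm{D},\mathrm{E};\ r=1,2,3)&\mathrm{B}_n^{(1)}&\mathrm{C}_n^{(1)}&\mathrm{F}_4^{(1)}&\mathrm{G}_2^{(1)}\\ \hline
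\Delta_\g&\mathrm{X}_N&\mathrm{A}_{2n-1}&\mathrm{D}_{n+1}&\mathrm{E}_6&\mathrm{D}_4
\end{array}
\]

Building on \cite{HL15}, Hernandez and Oya \cite{HO} constructed an isomorphism
\begin{equation}\label{eq:HO}
K_t(\cC_{\cQ,\mathrm{B}_n})\simeq K_t(\cC_{\cQ',\mathrm{A}_{2n-1}})
\end{equation}
between the quantum Grothendieck rings of two subcategories, each generated by finitely many fundamental modules. They deduced Hernandez's analogue \cite{H} of the Kazhdan--Lusztig conjecture for $\cC_{\cQ,\mathrm{B}_n}$. They also asked whether \eqref{eq:HO} comes from an equivalence of categories, and proposed to reach the whole category by gluing copies of $\cC_{\cQ}$.

The picture for Grothendieck rings is now essentially complete. Fujita, Hernandez, Oh and Oya \cite{FHOO} extended \eqref{eq:HO} to an isomorphism
\begin{equation}\label{eq:Psi}
\Psi\colon K_t(\cC^0_\g)\xrightarrow{\ \sim\ }K_t(\cC^0_{\g'})
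\end{equation}
for all untwisted $\g,\g'$ with $\Delta_\g=\Delta_{\g'}$, and proved the conjecture in type $\mathrm{B}$. Fujita and Qin \cite{FQ} proved it in all classical types. It has recently been obtained in all types by Chen, Su and Xu \cite{CSX}, and in a preprint of Tang which we know through \cite[\S1.8]{CSX}. The simple $q$-characters of twisted types were matched with untwisted ones by Negu\c{t} and Wang \cite{NW}. See \cite{VV} for the approach through Coulomb branches.

Less is known about the categories. Fujita \cite{Fuj} and Naoi \cite{Nao} proved that $\cC_\cQ$ is equivalent to a category of modules over quiver Hecke algebras of type $\Delta_\g$, which lifts \eqref{eq:HO}. For the categories $\cC^0_\g$ of types $\mathrm{A}_{2n-1}^{(1)}$ and $\mathrm{B}_n^{(1)}$, Kashiwara, Kim and Oh \cite{KKO} constructed functors from a third category to both, which match the simple objects. We are not aware of an earlier lift of \eqref{eq:Psi} to an equivalence, even of abelian categories.

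We establish the following classification (Theorem \ref{t:main}, Corollary \ref{c:class}):
\begin{equation}\label{eq:class}
\cC^0_\g\simeq\cC^0_{\g'}\ \text{as $\C$-linear monoidal categories}\quad\Longleftrightarrow\quad\Delta_\g\simeq\Delta_{\g'}.
\end{equation}
The quantum parameters on the two sides need not agree. We also obtain the following.
\begin{itemize}
\item[(E1)] If $\Delta_\g\simeq\Delta_{\g'}$, then $\cC_\g$ and $\cC_{\g'}$ are monoidally equivalent (Corollary \ref{c:class}).
\item[(E2)] The equivalence lifts $\Psi$ (Corollary \ref{c:Psi}). Together with Nakajima's theorem \cite{Nak}, this gives another proof of Hernandez's conjecture in all types.
\item[(E3)] The reflections of complete duality data of Kashiwara, Kim, Oh and Park \cite{KKOP} are induced by monoidal autoequivalences of $\cC^0_\g$ (Corollary \ref{c:refl}). In type $\mathrm{A}$ such autofunctors were known on an auxiliary category \cite{KKOPb}.
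\end{itemize}

Let us describe the proof. We start from a strong duality datum $\DD$ in the sense of \cite{KKOP}. The iterated duals of its members play the role of the copies of $\cC_\cQ$ to be glued. For two data of the same type we define an algebra $\cO(\DD',\DD)$ by relations $R'TT=TTR$ in the style of \cite{FRT}. We prove that $\cO(\DD,\DD)$ is the Hopf algebra of all matrix coefficients, and that $\cO(\DD',\DD)\neq0$. The first fact follows from a computation of extension groups using rigidity. The second is reduced to codimension two in the space of spectral parameters, where at most four tensor factors interact. Hopf--Galois theory \cite{Sch,Bic} then produces the equivalence. This last step is modelled on Bichon's treatment of the quantum groups of bilinear forms \cite{Bic03}. Our basic exact sequence \eqref{eq:boson} lifts the boson relation of \cite{HL15}; a diagrammatic categorification of that relation was given by Qunell \cite{Qun}.

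We do not treat twisted types at algebraic values of $q$, and we do not prove braid relations between the functors in (E3). The conjecture of \cite{FH} on monoidal Jantzen filtrations is not addressed either.

The paper is organized as follows. Section \ref{s:prel} recalls $R$-matrices and duality data. In Section \ref{s:norm} we normalize the $R$-matrices of a datum so that their poles depend only on its type. Section \ref{s:ext} computes extension groups and identifies certain projective modules. Section \ref{s:fam} contains the two main propositions, and Section \ref{s:main} constructs the equivalence. Section \ref{s:cor} proves \eqref{eq:class} and (E1)--(E3). Appendix \ref{a:spec} deals with algebraic values of $q$.

\subsection{}We use the following conventions.
\begin{itemize}
\item[(1)] A module over $\C[[z_1,\dots,z_n]]$ of finite type with a commuting action of $U'_q(\g)$ is viewed as a pro-object of $\cC_\g$, that is, as a pseudo-compact module. Tensor products are completed and morphisms are continuous. For $P=\varprojlim P_m$ and $Y\in\cC_\g$ we have $\Ext^j(P,Y)=\varinjlim\Ext^j(P_m,Y)$. We only use $j=0,1$.
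\item[(2)] $\add(P)$ is the class of direct summands of finite direct sums of copies of $P$.
\end{itemize}

\section{Quantum affine algebras and duality data}\label{s:prel}
In this section we collect the known results on which we rely. If $q$ is transcendental, there is a field isomorphism from $\C$ to the algebraic closure of $\C(\mathsf{q})$ sending $q$ to the indeterminate $\mathsf{q}$. Results stated for an indeterminate therefore apply to such $q$.

\subsection{Finite-dimensional modules and $R$-matrices}
Put $U=U'_q(\g)$. The category $\cC_\g$ is rigid. We write $\du M$ for the dual with $\ev\colon M\otimes\du M\to\one$ and $\coev\colon\one\to\du M\otimes M$. Thus
\begin{equation}\label{eq:adj}
\Ext^j(P,Y\otimes M)\simeq\Ext^j(P\otimes\du M,Y),\qquad \Ext^j(M\otimes P,Y)\simeq\Ext^j(P,\du M\otimes Y).
\end{equation}
The Hopf algebra $U$ is graded by $\deg e_0=-\deg f_0=1$. For an invertible scalar $x$, let $M_x$ be the twist of $M$ in which elements of degree $d$ are multiplied by $x^d$. The following facts are standard; see \cite{CP,EFK,Kas} and \cite[Section 2]{KKOP}.
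\begin{itemize}
\item[(U1)] $\du^2M\simeq M_c$ for a constant $c$ that is not a root of unity. The Grothendieck ring is commutative, and $\Ext^1(\one,\one)=0$.
\item[(U2)] The universal $R$-matrix gives isomorphisms $M\otimes N_x\to N_x\otimes M$ over $\C((x))$, natural in $M,N$ and compatible with tensor products.
\item[(U3)] If $M,N$ are simple, then $M\otimes N_x$ is simple for all but finitely many $x\in\C^\times$.
\end{itemize}
For simple $M,N$, the intertwiners $M\otimes N_x\to N_x\otimes M$ over $\C(x)$ form a line. Let $\Rn_{M,N}(x)$ be the one that fixes the product of highest weight vectors. These operators are unitary and satisfy the Yang--Baxter equation. Let $\mathbf{r}_{M,N}$ be the leading coefficient at $x=1$. Let $\dd(M,N)=\dd(N,M)$ be the sum of the pole orders at $x=1$ of $\Rn_{M,N}$ and of its inverse. It vanishes exactly when $\mathbf{r}_{M,N}$ is invertible.

Let $M_1,\dots,M_n,N$ be simple. The product of the $\Rn_{M_k,N}$ is proportional to the universal $R$-matrix. Hence
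\begin{equation}\label{eq:nat}
\text{it maps $W\otimes N_x$ to $N_x\otimes W$ for every submodule $W\subset M_1\otimes\dots\otimes M_n$.}
\end{equation}
In particular, if all $\dd(M_k,N)$ vanish, then $\dd(X,N)=0$ for every simple subquotient $X$ of $M_1\otimes\dots\otimes M_n$.

A simple module $L$ is \emph{real} if $L\otimes L$ is simple. Then $\Rn_{L,L}(1)=1$. We include the short proof of the next lemma, since we need it for numerical $q$.

\begin{lemma}[\cite{KKKO}]\label{l:KKKO}
Let $L$ be real and $X$ simple. Then $L\otimes X$ has a simple socle, which is a quotient of $X\otimes L$. The module $L\otimes X$ is simple if and only if $\dd(L,X)=0$.
\end{lemma}
\begin{proof}
Let $0\ne W\subset L\otimes X$ be a submodule. By \eqref{eq:nat} and $\Rn_{L,L}(1)=1$, the map $1\otimes\mathbf{r}_{X,L}$ sends $W\otimes L$ into $L\otimes W$. The contractions of $W$ with linear forms on $L$ span a non-zero submodule of $X$, hence all of $X$. So $W$ contains the image of $\mathbf{r}_{X,L}$. Both assertions follow.
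\end{proof}

\subsection{Duality data}
Let $\Delta$ be a disjoint union, possibly infinite, of Dynkin diagrams of type $\mathrm{ADE}$, with totally ordered vertex set $J$. A \emph{letter} is an element $a=(i,k)\in J\times\Z$. Its \emph{level} is $\ell(a)=k$, and $a^\pm=(i,k\pm1)$.

\begin{definition}[\cite{KKOP}]
A \emph{strong duality datum} of type $\Delta$ is a family $\DD=(L_i)_{i\in J}$ of real simple modules such that the modules $L_{(i,k)}:=\du^kL_i$ satisfy
\[
\dd(L_a,L_b)=\begin{cases}1&\text{if $b=a^\pm$, or if $a=(i,k)$, $b=(j,k)$ with $i,j$ adjacent},\\0&\text{otherwise.}\end{cases}
\]
We write $\dd(a,b)$ for this number. Let $\cC(\DD)$ be the smallest Serre subcategory of $\cC_\g$ containing all tensor products of the $L_a$.
\end{definition}

Note that $L_a\not\simeq L_{a^{++}}$, because $\dd(a^-,a)\neq\dd(a^-,a^{++})$.

Join two fundamental modules $V,W$ when $\dd(V,W)>0$. The connected components of this graph are countable, stable under $\du^{\pm1}$, and spectral shifts of each other. The category $\cC^0_\g$ is the monoidal Serre subcategory generated by one component. A strong duality datum in $\cC^0_\g$ is \emph{complete} if each simple object of $\cC^0_\g$ is the head of a product $\cdots\otimes\du X_1\otimes X_0\otimes\du^{-1}X_{-1}\otimes\cdots$, with the $X_k$ simple subquotients of products of the $L_i$. In that case $\cC(\DD)=\cC^0_\g$.

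\begin{theorem}[{\cite[Section 6]{KKOP}}]\label{t:KKOP}
Let $q$ be transcendental.
\begin{itemize}
\item[(1)] Each Q-datum $\cQ$ for $\g$ gives a complete duality datum $\DD_\cQ$ consisting of fundamental modules.
\item[(2)] Every complete duality datum has type $\Delta_\g$.
\item[(3)] If $\DD$ is complete and $i\in J$, then so is its reflection $\mathscr{S}_i\DD$. This is obtained by replacing $L_i$ by $\du L_i$, and $L_j$ by the head of $L_i\otimes L_j$ for $j$ adjacent to $i$.
\end{itemize}
\end{theorem}

For untwisted $\g$ and any $q$ that is not a root of unity, $\DD_\cQ$ is still a strong duality datum with $\cC(\DD_\cQ)=\cC^0_\g$; see Appendix \ref{a:spec}.

\section{The $R$-matrices of a duality datum}\label{s:norm}
In this section and the next, we fix a strong duality datum $\DD$ of type $\Delta$. We set up the structures that will be compared for different data.

\subsection{Normalization}
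Write $\hL_a=L_a(z)$ for the $\C[[z]]$-module $(L_a)_{e^z}$. The maps $\ev_a$ and $\coev_a$ between $L_a$ and $L_{a^+}$ remain $U$-linear when both factors carry the same variable.

\begin{lemma}\label{l:R}
There are intertwiners $R_{ab}(z-w)\colon L_a(z)\otimes L_b(w)\to L_b(w)\otimes L_a(z)$, with entries in $\C((z-w))$, having the following properties.
\begin{itemize}
\item[(R1)] They satisfy the Yang--Baxter equation and $R_{ba}(-u)R_{ab}(u)=1$.
\item[(R2)] $(\ev_a\otimes1)(1\otimes R_{ba^+})=(1\otimes\ev_a)(R_{ab}\otimes1)$ on $L_a(z)\otimes L_b(w)\otimes L_{a^+}(z)$.
\item[(R3)] $R_{aa}(0)=1$ and $R_{aa^+}(0)=\coev_a\,\ev_a$.
\item[(R4)] The pole order $\nu(a,b)\in\Z$ of $R_{ab}(u)$ at $u=0$ depends only on $\Delta,a,b$. We have $\nu(a,b)+\nu(b,a)=\dd(a,b)$ and $\nu(b,a^+)=\nu(a,b)$.
\end{itemize}
\end{lemma}
\begin{proof}
Every non-zero intertwiner is a scalar multiple of $\Rn$. So it is invertible, and the Yang--Baxter equation is automatic. Consider two operations on non-zero intertwiners. Inversion $\phi$ changes the pair $(a,b)$ into $(b,a)$. The operation
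\[
\mu(R)=(1\otimes1\otimes\ev_a)(1\otimes R\otimes1)(\coev_a\otimes1\otimes1)
\]
changes $(a,b)$ into $(b,a^+)$. It is a partial transposition, so it is bijective and preserves pole orders. Its square is the full transposition, which commutes with $\phi$. Hence $\phi\mu$ and $\mu\phi$ commute, and conjugation by $\phi$ exchanges them.

In level $0$, take $R_{ii}=\Rn$. For $i<j$ take $R_{ij}$ regular and non-zero at $u=0$, and $R_{ji}=\phi R_{ij}$. Then put $R_{(i,k),(j,l)}=(\phi\mu)^k(\mu\phi)^lR_{ij}$. We get $\phi R_{ab}=R_{ba}$ and $\mu R_{ab}=R_{ba^+}$. These are (R1) and (R2). Property (R3) follows from $R_{ii}(0)=1$ by applying powers of $\mu$. The two identities in (R4) are now clear, and they determine $\nu$ from its values in level $0$.
\end{proof}

Put $r_{ab}(u)=u^{\nu(a,b)}R_{ab}(u)$. It is regular, and it is invertible if $\dd(a,b)=0$. We have $\nu(a,a^+)=0$ and $\nu(a^+,a)=1$. So an element $x$ lies in the image of $r_{a^+a}$ exactly when $R_{aa^+}x$ is divisible by $z-w$. By (R3) this gives an exact sequence
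\begin{equation}\label{eq:boson}
0\to L_{a^+}(w)\otimes L_a(z)\xrightarrow{\ r_{a^+a}\ }L_a(z)\otimes L_{a^+}(w)\xrightarrow{\ \ev_a|_{w=z}\ }\C[[z]]\to0,
\end{equation}
where $U$ acts trivially on $\C[[z]]$. Setting $w=0$ gives the exact sequence
\begin{equation}\label{eq:boson0}
0\to L_{a^+}\otimes\hL_a\to\hL_a\otimes L_{a^+}\xrightarrow{\ \ev^0\ }\one\to0.
\end{equation}

\subsection{Words and lattices}
For a word $\ba=(a_1,\dots,a_n)$ put $M(\ba)=L_{a_1}\otimes\dots\otimes L_{a_n}$ and $\hM(\ba)=L_{a_1}(z_1)\otimes\dots\otimes L_{a_n}(z_n)$. The \emph{content} of $\ba$ is the formal sum $\beta=\sum_ka_k=\sum_a\beta_aa$. We set $\beta!=\prod_a\beta_a!$. Write $\gamma\le\beta$ if $\beta-\gamma$ is a sum of terms $a+a^+$. A word is \emph{increasing} or \emph{decreasing} if its sequence of levels is weakly so.

It is convenient to name the tensor factors. Let $S$ be a finite set with letters $(a_s)_{s\in S}$ of content $\beta$. Put $A_S=\C[[z_s\mid s\in S]]$, with fraction field $K_S$. Each total order $\sigma$ on $S$ gives a word, and a free $A_S$-module $M_\sigma=\bigotimes_sL_{a_s}(z_s)$. By (R1), the $R_{ab}$ identify all the $K_S\otimes M_\sigma$ with a single space $M_S$. The group $\mathfrak{S}_\beta$ of permutations of $S$ preserving the letters acts semilinearly on $M_S$. The lattices $M_\sigma\subset M_S$ have the following properties.
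\begin{itemize}
\item[(L1)] If $\sigma'$ arises from $\sigma$ by exchanging neighbours $s<t$, then $(z_s-z_t)^{\nu(a_s,a_t)}M_\sigma\subset M_{\sigma'}$. Equality holds if $\dd(a_s,a_t)=0$.
\item[(L2)] For a prime $\fp\subset A_S$, the localization $(M_\sigma)_\fp$ depends only on the relative order of those $s,t$ with $z_s-z_t\in\fp$.
\end{itemize}

Call $p=(s,t)$ \emph{contractible} if $a_t=a_s^+$. Put $h_p=z_s-z_t$, and let $K_p$ be the fraction field of $A_S/(h_p)$. If $t$ immediately follows $s$ in $\sigma$, then $\ev$ defines a map
\[
c_p\colon(M_\sigma)_{(h_p)}\to K_p\otimes_{K_{S\setminus p}}M_{S\setminus p}.
\]
By (R1) and (R2), it does not depend on $\sigma$. By (L2), it is defined on $M_\sigma$ for every $\sigma$ with $s<t$. By \eqref{eq:boson},
\begin{equation}\label{eq:kerc}
\ker c_p=h_p\,(M_{\sigma'})_{(h_p)}\quad\text{for every $\sigma'$ with $t<s$.}
\end{equation}
Put $Q_S=\bigoplus_pK_p\otimes M_{S\setminus p}$, the sum being over the contractible pairs. For increasing $\sigma$ we get a map $c=(c_p)\colon M_\sigma\to Q_S$.

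\begin{lemma}\label{l:cok}
Let $\sigma$ be increasing, and let $\sigma^\downarrow$ be the decreasing order which agrees with $\sigma$ inside each level. Put $\pi=\prod_{\ell(a_s)>\ell(a_t)}(z_s-z_t)^{\nu(a_s,a_t)}$. Then the kernel of $c\colon M_\sigma\to Q_S$ is $\pi M_{\sigma^\downarrow}$. The quotient $M_\sigma/\pi M_{\sigma^\downarrow}$ has a finite filtration with layers $\hM(\bb)[[z]]$, where the words $\bb$ have contents $<\beta$.
\end{lemma}
\begin{proof}
Pass from $\sigma^\downarrow$ to $\sigma$ by exchanging neighbours of different levels, each pair once. By (L1) this gives an increasing chain of lattices from $\pi M_{\sigma^\downarrow}$ to $M_\sigma$. A step is an equality unless the pair $p$ is contractible. In that case \eqref{eq:boson} describes the layer, and shows that $c_p$ kills the smaller lattice and is injective on the layer.
\end{proof}

\subsection{Quiver Hecke algebras}
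Let $R_k$ be the operator $R_{a_ka_{k+1}}$ on the factors $k,k+1$ of $\hM(\ba)$, followed by the exchange of $z_k$ and $z_{k+1}$. Following \cite[Section 3]{KKK}, put
\[
\tau_k=R_k\,(z_k-z_{k+1})^{\nu(a_k,a_{k+1})}\ \text{ if }a_k\ne a_{k+1},\qquad\tau_k=(z_k-z_{k+1})^{-1}(R_k-1)\ \text{ if }a_k=a_{k+1}.
\]
These are $U$-linear maps between the modules $\hM(\ba)$.

Let $\Mu_\beta$ (resp.\ $\Md_\beta$) be the direct sum of the $\hM(\ba)$ over the increasing (resp.\ decreasing) words of content $\beta$. By (R1) and \cite[Section 3]{KKK}, the projections $e(\ba)$, the variables, and the $\tau_k$ within a level satisfy the quiver Hecke relations for $Q_{ab}(u,v)=(u-v)^{\nu(a,b)}(v-u)^{\nu(b,a)}$. So $\Mu_\beta$ and $\Md_\beta$ are left modules over $\cH_\beta$, the completed tensor product over the levels of quiver Hecke algebras of type $\Delta$. By (R4), $\cH_\beta$ does not depend on $\DD$.

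A product of operators $\tau_k$ carrying one factor across all the factors of another level is, in $M_S$, multiplication by a function symmetric in the equal letters of that level. It therefore commutes with the quiver Hecke operators of that level. In particular, multiplication by $\pi$ is a $U$-linear and $\cH_\beta$-linear embedding
\[
\iota\colon\Md_\beta\hookrightarrow\Mu_\beta.
\]

For an increasing word $\bb$ of content $\beta$, let $Y_{\bb}=e(\bb)\cH_\beta/\sum_kz_ke(\bb)\cH_\beta$. We use three known facts.
\begin{itemize}
\item[(H1)] $\cH_\beta$ is free of finite rank over its centre $Z_\beta\simeq A_S^{\mathfrak{S}_\beta}$, and $\dim Y_{\bb}\,e(\ba)=\beta!$ for each of its idempotents $e(\ba)$ \cite{KL}.
\item[(H2)] Every simple right $\cH_\beta$-module embeds in some $Y_{\bb}$. Indeed it is a quotient of one, simple modules are self-dual, and the dual of $Y_{\bb}$ is again of this form \cite[Theorem 2.2]{LV}.
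\item[(H3)] A finitely generated left or right $\cH_\beta$-module which is free over $Z_\beta$ is projective. This follows from the finiteness of the global dimension in finite type \cite{Kat,McN}; see \cite[Proposition 3.7]{KKK}.
\end{itemize}
By (H3), $\Mu_\beta$ is projective over $\cH_\beta$. Hence $\nabla(Y):=Y\otimes_{\cH_\beta}\Mu_\beta$ is an exact functor from finite-dimensional right $\cH_\beta$-modules to $\cC(\DD)$. We have $\nabla(Y_{\bb})=M(\bb)$.

\section{Extensions and projective modules}\label{s:ext}
In this section we show that $\Md_\beta$ is projective in a suitable truncation of $\cC(\DD)$, with endomorphism ring $\cH_\beta$.

\subsection{A vanishing lemma}
Let $\cC^{\le l}$ be the Serre subcategory generated by the $M(\ba)$ whose letters have levels $\le l$.

\begin{lemma}\label{l:link}
Let $\ell(a)=l$ and $j\in\{0,1\}$.
\begin{itemize}
\item[(1)] $\Ext^j(X,L_a)=0$ for $X\in\cC^{\le l-1}$.
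\item[(2)] $\Ext^j(L_a\otimes P,Y)=\Ext^j(\hL_a\otimes P,Y)=0$ for $Y\in\cC^{\le l-1}$ and every pro-object $P$ of $\cC^{\le l}$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) We may assume that $X$ is simple. Put $L=L_a$ and $N_m=\du^mL$. By \eqref{eq:nat}, $\dd(N_m,X)=0$ for $m\ge1$. Since $\dd(N_1,L)=1$, we have $X\not\simeq L$, which settles $j=0$.

Let $0\to L\to E\to X\to0$ be exact. Call a morphism between $E\otimes N_m$ and $N_m\otimes E$ \emph{good} if it respects the submodules coming from $L$ and is non-zero on both layers. By (U2) there is an isomorphism $E\otimes L_x\to L_x\otimes E$ over $\C((x))$ respecting these submodules. The conditions on such a map are linear over $\C(x)$, apart from invertibility. So there is one over $\C(x)$, and it can be specialized at almost every $x$. By (U1) we get a good map $E\otimes N_m\to N_m\otimes E$ for some even $m\geq2$.

Partial transposition turns it into a good map $N_{m-1}\otimes E\to E\otimes N_{m-1}$. If $m-1\ge2$, all layers are simple by Lemma \ref{l:KKKO}. The map is then invertible, and its inverse is good. Repeating this, we reach a good map $f\colon N_1\otimes E\to E\otimes N_1$.

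On the layer of $X$, the map $f$ is an isomorphism. On the layer of $L$, it is a non-zero element of $\Hom(N_1\otimes L,L\otimes N_1)\simeq\Hom(L\otimes N_2,N_2\otimes L)=\C$. So there it is a multiple of $r_{a^+a}(0)$, whose cokernel is $\ev\colon L\otimes N_1\to\one$ by \eqref{eq:boson}. By the snake lemma, $\ev$ extends to $E\otimes N_1\to\one$. The adjoint map $E\to L$ splits the extension.

(2) By \eqref{eq:adj}, $\Ext^j(L_a\otimes P,Y)\simeq\Ext^j(P\otimes\du Y,L_{a^+})$, which vanishes by (1). The case of $\hL_a$ follows by d\'evissage and passage to the limit.
\end{proof}

\subsection{Morphisms between tensor products}
\begin{proposition}\label{p:wick}
Let $\ba$ be decreasing of content $\gamma$, and let $\bb$ be increasing of content $\beta$. Then
\[
\Ext^1(\hM(\ba),M(\bb))=0,\qquad\dim\Hom(\hM(\ba),M(\bb))=\delta_{\beta\gamma}\,\beta!.
\]
If $\beta=\gamma$, every such morphism is the reduction modulo $(z_1,\dots,z_n)$ of a map in $\iota\,\cH_\beta$.
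\end{proposition}
\begin{proof}
We use induction on the length of $\bb$. For $\bb$ empty, use Lemma \ref{l:link}(2) if $\ba$ is non-empty, and (U1) otherwise.

Let $\bb=(\bb',b)$ and $\ba=(a_1,\dots,a_n)$. By \eqref{eq:adj} we must compute $\Ext^j(P,M(\bb'))$ for $P=\hM(\ba)\otimes L_{b^+}$. Let $n_0$ be the number of letters of $\ba$ of level $>\ell(b)$. For $n_0\le s\le n$ put
\[
P_s=\hM(a_1,\dots,a_s)\otimes L_{b^+}\otimes\hM(a_{s+1},\dots,a_n).
\]
The maps $r_{b^+a_s}$ give inclusions $P_{n_0}\subset\dots\subset P_n=P$. If $a_s\neq b$, then $P_s=P_{s-1}$. If $a_s=b$, then by \eqref{eq:boson0} the map $\ev^0$ identifies $P_s/P_{s-1}$ with $\hM(\ba\setminus s)$, where $\ba\setminus s$ is $\ba$ without its $s$-th letter. By Lemma \ref{l:link}(2), applied to the first factor, $\Ext^j(P_{n_0},M(\bb'))=0$ for $j=0,1$.

For every letter $a$ with $\ell(a)\le\ell(b)$ we have
\begin{equation}\label{eq:slide}
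(1\otimes\ev^0)(\tau_1\otimes1)(1\otimes r_{b^+a})=\pm\,\ev^0\otimes1\qquad\text{on }\hL_b\otimes L_{b^+}\otimes\hL_a.
\end{equation}
For $a\ne b$ this follows from (R1) and (R2), since $\nu(b,a)+\nu(b^+,a)=\dd(a,b^+)=0$. For $a=b$, the term $-1$ in $\tau_1$ contributes nothing, because $\ev^0r_{b^+b}=0$. In the other term the denominator of $\tau_1$ cancels the scalar factor of $r_{b^+b}$, and (R1), (R2) apply again.

For $a_s=b$ define $\psi_s=(1\otimes\ev^0)(\tau_{n-1}\cdots\tau_s\otimes1)\colon P\to\hM(\ba\setminus s)$. Repeated use of \eqref{eq:slide} shows that $\psi_s$ restricts to $\pm\ev^0$ on $P_s$. By triangularity, the $\psi_s$ identify $P/P_{n_0}$ with $\bigoplus_{a_s=b}\hM(\ba\setminus s)$. Therefore
\[
\Ext^j(\hM(\ba),M(\bb))\simeq\bigoplus_{a_s=b}\Ext^j(\hM(\ba\setminus s),M(\bb'))\qquad(j=0,1),
\]
and the two formulas follow by induction.

Let $\beta=\gamma$. By induction, the morphisms are spanned by the reductions of the maps $(\iota\rho'\otimes1)\tau_{n-1}\cdots\tau_s$ with $\rho'\in\cH_{\beta-b}$. Write $\tau_{n-1}\cdots\tau_s=\kappa\rho$, where $\rho\in\cH_\beta$ and $\kappa$ carries $b$ across all lower levels. Then $\kappa$ commutes with $\rho'$, and $(\iota\otimes1)\kappa=\iota$. So the map lies in $\iota\,\cH_\beta$.
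\end{proof}

\subsection{Simple and projective modules}
For a finite set $\Gamma$ of contents that is closed downwards for $\le$, let $\cC_\Gamma$ be the Serre subcategory generated by the $M(\ba)$ with content in $\Gamma$. We call such a $\Gamma$ a \emph{lower set}. The notation $\cC_{<\beta}$ has the obvious meaning.

\begin{proposition}\label{p:simple}
Let $Y$ be a finite-dimensional right $\cH_\beta$-module.
\begin{itemize}
\item[(1)] The map $\theta_Y\colon Y\to\Hom(\Md_\beta,\nabla Y)$, $y\mapsto(m\mapsto y\otimes\iota m)$, is bijective. Moreover $\Hom(\Md_\gamma,\nabla Y)=0$ for $\gamma\ne\beta$, and $\Ext^1(\Md_\gamma,\nabla Y)=0$ for all $\gamma$.
\item[(2)] If $Y$ is simple, then $\nabla Y$ has a simple socle $X(Y)$. It is a quotient of $\Md_\beta$, and $\nabla Y/X(Y)\in\cC_{<\beta}$.
\item[(3)] The simple objects of $\cC_\Gamma$ are the $X(Y)$ for simple $Y$ of content in $\Gamma$.
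\end{itemize}
\end{proposition}
\begin{proof}
(1) By Proposition \ref{p:wick} and (H1), $\theta_{Y_{\bb}}$ is a surjection between spaces of equal dimension. By (H2), $\theta_Y$ is injective for simple $Y$, hence for all $Y$. For simple $Y\subset Y_{\bb}$, the injectivity of $\theta_{Y_{\bb}/Y}$ shows that $\theta_Y$ is bijective. Left exactness now gives $\dim\Hom(\Md_\beta,\nabla Y)\le\dim Y$ for all $Y$, so $\theta_Y$ is always bijective.

For $\gamma\neq\beta$, the space $\Hom(\Md_\gamma,\nabla Y)$ vanishes for $Y=Y_{\bb}$, hence for simple $Y$, hence for all $Y$. So $\Hom(\Md_\gamma,\nabla(-))$ is exact for every $\gamma$. For simple $Y\subset Y_{\bb}$, it follows that $\Ext^1(\Md_\gamma,\nabla Y)$ embeds in $\Ext^1(\Md_\gamma,M(\bb))=0$. D\'evissage gives the general case.

(2), (3) Statement (3) follows from (2) for the contents in $\Gamma$, since $M(\bb)=\nabla(Y_{\bb})$ and $[M(\ba)]$ depends only on the content. We prove (2) by induction on the length of $\beta$, the case $\beta=0$ being trivial.

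Let $X(Y)$ be the image of $Y\otimes\Md_\beta\to\nabla Y$. It is non-zero by (1), and its cokernel lies in $\cC_{<\beta}$ by Lemma \ref{l:cok}. Let $X\subset\nabla Y$ be a simple submodule. By (H2), $X\subset M(\bb)$ for an increasing word $\bb=(b,\bb')$. So $X\subset L_b\otimes X'$ for a simple subquotient $X'$ of $M(\bb')$. By Lemma \ref{l:KKKO}, $X$ is a quotient of $X'\otimes L_b$.

By induction, $X'$ is a quotient of $\hM(\ba')$ for a decreasing word $\ba'$ of content $\le\beta-b$. As $b$ has minimal level, $(\ba',b)$ is decreasing, and $X$ is a quotient of $\hM(\ba',b)$. By (1), this word has content $\beta$. Thus $\Hom(\Md_\beta,X)$ is a non-zero submodule of the simple module $\Hom(\Md_\beta,\nabla Y)\simeq Y$. The two are equal, so $X=X(Y)$.
\end{proof}

\begin{corollary}\label{c:proj}
Let $\beta$ be maximal in a lower set $\Gamma$. Then $\Md_\beta$ is a projective pro-object of $\cC_\Gamma$, of finite length modulo its radical. Its simple quotients are exactly the simple objects of $\cC_\Gamma$ outside $\cC_{\Gamma\setminus\beta}$. Moreover $\End_U(\Md_\beta)=\cH_\beta$.
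\end{corollary}
\begin{proof}
Let $Y$ be simple of content $\gamma\in\Gamma$. By Proposition \ref{p:simple}, $\Hom(\Md_\beta,X(Y))$ is $Y$ if $\gamma=\beta$ and $0$ otherwise. Since $\beta$ is maximal, $\Hom(\Md_\beta,\nabla Y/X(Y))=0$. So $\Ext^1(\Md_\beta,X(Y))$ embeds in $\Ext^1(\Md_\beta,\nabla Y)=0$. This proves the first two assertions.

By Lemma \ref{l:cok}, $\Hom(\Md_\beta,\Mu_\beta/\Md_\beta)=0$. Hence $\End_U(\Md_\beta)=\Hom_U(\Md_\beta,\Mu_\beta)$. This equals $\cH_\beta$, by Proposition \ref{p:simple}(1) applied to the quotients of $\cH_\beta$ by the powers of the maximal ideal of $Z_\beta$.
\end{proof}

\begin{remark}
If $\beta$ is supported in one level, then $\{\beta\}$ is a lower set and $\Md_\beta=\Mu_\beta$. The corollary then says that $\nabla$ is an equivalence onto $\cC_{\{\beta\}}$. For $\DD=\DD_\cQ$ this is the theorem of Fujita and Naoi \cite{Fuj,Nao}, which we have not used.
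\end{remark}

\section{Compatible families}\label{s:fam}
In this section we compare two strong duality data $\DD,\DD'$ of the same type $\Delta$, possibly over different quantum affine algebras. Primes denote the objects attached to $\DD'$. We stress that $\nu$, $\pi$ and $\cH_\beta$ are the same for both.

\begin{definition}
For a lower set $\Gamma$, let $N_\Gamma(\DD',\DD)$ be the space of families of $\C[[z_1,\dots,z_n]]$-linear maps $\eta_{\ba}\colon\hM(\ba)\to\hM'(\ba)$, indexed by the words with content in $\Gamma$, such that
\begin{itemize}
\item[(N1)] they intertwine $R_k$ with $R'_k$ for all $k$;
\item[(N2)] whenever $a_{k+1}=a_k^+$, they intertwine the contractions $\ev$ and $\ev'$ of the factors $k,k+1$ at $z_k=z_{k+1}$.
\end{itemize}
\end{definition}

Condition (N1) says that the $\eta_{\ba}$ of a given content come from one $\mathfrak{S}_\beta$-equivariant $K_S$-linear map $\eta_S\colon M_S\to M'_S$ with $\eta_S(M_\sigma)\subset M'_\sigma$ for all $\sigma$. Condition (N2) says that $c'_p\eta_S=(1\otimes\eta_{S\setminus p})c_p$ for all contractible $p$.

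\subsection{Extension of families}
\begin{proposition}\label{p:extend}
Let $\beta$ be maximal in a lower set $\Gamma$. Then restriction gives an exact sequence
\[
0\to\Hom_{\cH_\beta}(\Mu_\beta,\mathbf{M}'^{\downarrow}_\beta)\to N_\Gamma(\DD',\DD)\to N_{\Gamma\setminus\beta}(\DD',\DD)\to0.
\]
\end{proposition}
\begin{proof}
Let $\eta\in N_{\Gamma\setminus\beta}(\DD',\DD)$. Fix $S$ of content $\beta$ and write $A=A_S$. The maps $1\otimes\eta_{S\setminus p}$ define an $A$-linear, $\mathfrak{S}_\beta$-equivariant map $\bar\eta\colon Q_S\to Q'_S$.

\begin{claim*}
For increasing $\sigma$ we have $\bar\eta(c(M_\sigma))\subset c'(M'_\sigma)$.
\end{claim*}
\begin{proof}[Proof of Claim]
We first show that it suffices to check this at the primes of height $\le2$. Put $G=c'(M'_\sigma)$. By Lemma \ref{l:cok}, $G$ has projective dimension $\le1$ over $A$. Let $y\in Q'_S$ lie in $G_\fp$ for all such primes, and suppose that $y\notin G$. A minimal prime $\mathfrak{q}$ of the support of $(G+Ay)/G$ then has height $\ge3$. Let $\kappa$ be its residue field. The associated primes of $Q'_S$ have height one, so the non-zero space $\Hom(\kappa,((G+Ay)/G)_{\mathfrak{q}})$ embeds in $\Ext^1_{A_{\mathfrak{q}}}(\kappa,G_{\mathfrak{q}})$. The latter vanishes, since $G_{\mathfrak{q}}$ has depth $\ge2$. This is a contradiction.

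Now let $\fp$ have height $\le2$. Call $s,t$ \emph{close} if $z_s-z_t\in\fp$. Apart from singletons, there is either one class of three close elements or at most two classes of two. Only close contractible pairs contribute to $(Q_S)_\fp$, and there are at most two of them. By (L2) we may replace $\sigma$ by an order in which every class is an interval with increasing levels. Put $X=(M_\sigma)_\fp$ and $X_p=(A/h_p)_\fp\otimes M_{\sigma\setminus p}$. Note that $\bar\eta(X_p)\subset X'_p$. If there is no close contractible pair, there is nothing to prove.

Suppose that there is exactly one, $p=(s,t)$. If $s,t$ are neighbours, then $c(X)=X_p$. Otherwise there is one element $r$ between them, of the level of $s$ or of $t$. In the first case $a_r\ne a_s$, so $\dd(a_r,a_t)=0$. In the second case $\dd(a_s,a_r)=0$ for the same reason. By (L1), $c(X)=fX_p$ for a scalar $f\in K_p$ which depends only on $\nu$. So $c'(X')=fX'_p$ as well, and the inclusion holds.

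Suppose that there are two, $p_1$ and $p_2$. Then $\fp=(h_{p_1},h_{p_2})$. Each $c_{p_i}$ maps $X$ onto $X_{p_i}$; here we use that exchanging two equal letters does not change the lattice. So $c(X)$ is the fibre product of $X_{p_1}$ and $X_{p_2}$ over $X/(\ker c_{p_1}+\ker c_{p_2})$. This quotient is killed by $\fp$, so it can be computed modulo $\fp$. There are three cases.
\begin{itemize}
\item[(a)] The pairs are disjoint. Then $c(X)$ consists of the $(y_1,y_2)$ for which the contraction of $y_1$ along $p_2$ and the contraction of $y_2$ along $p_1$ agree modulo $\fp$. By (N2), $\bar\eta$ preserves this condition.
\item[(b)] The class has letters $a,a^+,a^{++}$. The kernels of $\ev_a\otimes1$ and $1\otimes\ev_{a^+}$ span $M(a,a^+,a^{++})$, since the quotient by their sum is a common quotient of $L_{a^{++}}$ and $L_a$. So $c(X)=X_{p_1}\oplus X_{p_2}$.
\item[(c)] The class has letters $a,a,a^+$ or $a,a^+,a^+$. Then $\sigma\setminus p_1$ and $\sigma\setminus p_2$ have the same word $\bb$, and $c_{p_1}\equiv c_{p_2}$ modulo $\fp$ by (R3). So $c(X)$ consists of the $(y_1,y_2)$ with $y_1\equiv y_2$ modulo $\fp$. Both components of $\bar\eta$ are given by the series $\eta_{\bb}$, in variables that agree modulo $\fp$. So $\bar\eta$ preserves this condition.
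\end{itemize}
The same descriptions hold for $\DD'$, which proves the Claim.
\end{proof}

By the Claim and Lemma \ref{l:cok}, $\bar\eta$ induces a map
\begin{equation}\label{eq:quot}
\Mu_\beta/\Md_\beta\to\mathbf{M}'^{\uparrow}_\beta/\mathbf{M}'^{\downarrow}_\beta.
\end{equation}
It is $\cH_\beta$-linear. Indeed, on $M_S$ each generator $\tau_k$ of $\cH_\beta$ is either a power of $z_r-z_{r'}$ or the operator $(z_r-z_{r'})^{-1}(g-1)$. Here $r,r'$ have the same level, and $g\in\mathfrak{S}_\beta$ is their transposition. Since $z_r-z_{r'}$ is invertible in every $K_p$, these formulas also act on $Q_S$ and $Q'_S$. They commute with $c$, $c'$ and $\bar\eta$.

By (H3), the map \eqref{eq:quot} lifts to an $\cH_\beta$-linear map $\Mu_\beta\to\mathbf{M}'^{\uparrow}_\beta$. Such a lift is the same as an equivariant map $\eta_S\colon M_S\to M'_S$ which sends $M_\sigma$ into $M'_\sigma$ for all increasing $\sigma$ and satisfies $c'\eta_S=\bar\eta c$.

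We check that then $\eta_S(M_\sigma)\subset M'_\sigma$ for every $\sigma$. As the lattices are free, it suffices to do this at each prime of height one. By (L2), the localized lattice is that of an increasing order, unless the prime is $(z_s-z_t)$ with $\ell(a_s)<\ell(a_t)$ and $t<s$ in $\sigma$. In this case, if $\dd(a_s,a_t)=0$, it differs from the increasing one by a scalar depending only on $\nu$. Otherwise $p=(s,t)$ is contractible, and by \eqref{eq:kerc} the lattice is $h_p^{-1}\ker c_p$. This is sent into $h_p^{-1}\ker c'_p$.

So the extensions of $\eta$ to $\Gamma$ are exactly the $\cH_\beta$-linear lifts of \eqref{eq:quot}. This proves surjectivity, and the case $\eta=0$ gives the kernel.
\end{proof}

\subsection{The case $\DD'=\DD$}
Let $B_\Gamma=\varprojlim_{X\in\cC_\Gamma}U/\operatorname{Ann}(X)$. This is a pseudo-compact algebra, whose finite-dimensional continuous modules form $\cC_\Gamma$. It acts on the $\hM(\ba)$ with content in $\Gamma$, compatibly with the $R_k$ and the contractions.

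\begin{proposition}\label{p:double}
The action map $B_\Gamma\to N_\Gamma(\DD,\DD)$ is bijective.
\end{proposition}
\begin{proof}
We use induction on $\#\Gamma$, starting from the empty set. Let $\beta\in\Gamma$ be maximal, write $B=B_\Gamma$, and drop the index $\beta$. Choose an idempotent $e\in B$ such that $Be$ is the sum of the projective covers of the $X(Y)$, for the simple $\cH$-modules $Y$. By Corollary \ref{c:proj}, $\add(Be)=\add(\Md)$ and $\End_B(\Md)=\cH$. In particular $Be$ is finitely generated over $eBe$, so the ideal $BeB$ is closed. Hence $B/BeB=B_{\Gamma\setminus\beta}$. By Proposition \ref{p:extend} and the induction hypothesis, it remains to show that
\begin{equation}\label{eq:cell}
BeB\to\Hom_\cH(\Mu,\Md)
\end{equation}
is bijective.

Put $P=e\Md$, which equals $e\Mu$ by Lemma \ref{l:cok}. It is a projective generator over $eBe$ with endomorphism ring $\cH$, and $\Md=Be\otimes_{eBe}P$. By Morita theory, $eBe=\End_\cH(P)$.

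We claim that the right $B$-module $\Hom_\cH(\Mu,P)$ lies in $\add(eB)$. The module $P$ is free over $Z$. By (H3) its $Z$-dual is projective, so $P\in\add(\Hom_Z(\cH,Z))$. It therefore suffices to treat
\[
\Hom_\cH(\Mu,\Hom_Z(\cH,Z))=\Hom_Z(\Mu,Z)\simeq\bigoplus_{\bb\ \text{increasing}}\Hom_A(\hM(\bb),A),
\]
where $A=\C[[z_1,\dots,z_n]]$ and we used $\Hom_Z(A,Z)\simeq A$. The antipode turns the summand of $\bb=(b_1,\dots,b_n)$ into the left module $\hM(b_n^+,\dots,b_1^+)$, and this word is decreasing. Let $\Gamma^+$ and $\beta^+$ be obtained by raising all levels by one. Then $\du$ exchanges $\cC_\Gamma$ with $\cC_{\Gamma^+}$, and $\cC_{\Gamma\setminus\beta}$ with $\cC_{\Gamma^+\setminus\beta^+}$. The claim now follows from Corollary \ref{c:proj} for $\beta^+\in\Gamma^+$.

The action map $eB\to\Hom_\cH(\Mu,P)$ is thus a morphism in $\add(eB)$. After right multiplication by $e$, it becomes the isomorphism $eBe\to\End_\cH(P)$. So it is an isomorphism. Since $\Mu$ is projective over $\cH$, we obtain
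\[
Be\otimes_{eBe}eB\simeq\Hom_\cH(\Mu,Be\otimes_{eBe}P)=\Hom_\cH(\Mu,\Md).
\]
This isomorphism is the composite of the surjection $Be\otimes_{eBe}eB\to BeB$ with \eqref{eq:cell}. Hence \eqref{eq:cell} is bijective.
\end{proof}

\section{The equivalence $\bF$}\label{s:main}
In this section we restate Propositions \ref{p:extend} and \ref{p:double} in terms of Hopf algebras, and prove the main theorem.

\begin{definition}
Let $\cO(\DD',\DD)$ be the algebra generated by the coefficients of the entries of matrices $T_a(z)=\sum_{m\geq0}T_{a,m}z^m$, one for each letter $a$, of the shape of $\Hom_\C(L_a,L'_a)$. The relations are
\begin{align}
r'_{ab}(z-w)\,T_a(z)_1T_b(w)_2&=T_b(w)_1T_a(z)_2\,r_{ab}(z-w),\label{eq:RTT}\\
\ev'_a\,T_a(z)_1T_{a^+}(z)_2&=\ev_a,\label{eq:evT}
\end{align}
where subscripts indicate tensor factors.
\end{definition}

A linear form on the free algebra is the same as an arbitrary family $(\eta_{\ba})$, namely its values on the products $T_{a_1}(z_1)_1\cdots T_{a_n}(z_n)_n$. It kills the ideal of relations exactly when (N1) and (N2) hold. Thus
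\begin{equation}\label{eq:dual}
\cO(\DD',\DD)^*=\varprojlim_\Gamma N_\Gamma(\DD',\DD).
\end{equation}

Let $H(\DD)\subset U^*$ be the Hopf algebra of matrix coefficients of the objects of $\cC(\DD)$. Its finite-dimensional right comodules form the monoidal category $\cC(\DD)$.

\begin{theorem}\label{t:pres}
\begin{itemize}
\item[(1)] Sending $T_a(z)$ to the matrix of coefficients of $\hL_a$ defines an isomorphism $\cO(\DD,\DD)\simeq H(\DD)$.
\item[(2)] $\cO(\DD',\DD)\ne0$.
\end{itemize}
\end{theorem}
\begin{proof}
By \eqref{eq:dual}, the transpose of the map in (1) is the limit of the bijections of Proposition \ref{p:double}. For (2), start from $\eta_\emptyset=1$. Extend it to all words by induction on the length, applying Proposition \ref{p:extend} to $\{\gamma\mid\gamma\le\beta\}$ for each $\beta$. This gives a non-zero element of \eqref{eq:dual}.
\end{proof}

A \emph{cogroupoid} consists of algebras $C(X,Y)$, algebra maps $C(X,Y)\to C(X,W)\otimes C(W,Y)$ and $C(X,X)\to\C$, and antipodes $C(X,Y)\to C(Y,X)$, subject to the evident analogues of the Hopf algebra axioms.

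\begin{theorem}[{\cite[Theorem 2.12]{Bic}, after \cite{Sch}}]\label{t:Bichon}
If all the algebras $C(X,Y)$ of a cogroupoid are non-zero, then $V\mapsto V\,\square_{C(X,X)}\,C(X,Y)$ is a linear monoidal equivalence from right $C(X,X)$-comodules to right $C(Y,Y)$-comodules.
\end{theorem}

We can now prove the main result.

\begin{theorem}\label{t:main}
Let $\DD=(L_i)$ and $\DD'=(L'_i)$ be strong duality data of the same type, over two quantum affine algebras. Then there is a $\C$-linear monoidal equivalence
\[
\bF\colon\cC(\DD)\xrightarrow{\ \sim\ }\cC(\DD')\qquad\text{with}\qquad\bF(\du^kL_i)\simeq\du^kL'_i\quad(i\in J,\ k\in\Z).
\]
\end{theorem}
\begin{proof}
We check that the four algebras attached to $\DD,\DD'$ form a cogroupoid. Matrix multiplication $T_a(z)\mapsto T_a(z)\otimes T_a(z)$ and the assignment $T_a(z)\mapsto1$ respect \eqref{eq:RTT} and \eqref{eq:evT}. They define the coproducts and counits. With these, the map in Theorem \ref{t:pres}(1) is an isomorphism of bialgebras.

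Choose bases of the $L_a$ and of the $L'_a$ that are dual under the evaluations, and let $\mathsf{t}$ denote transposition. Then \eqref{eq:evT} reads $T_a^{\mathsf{t}}T_{a^+}=1$. Put $b=a^+$ and $w=z$ in \eqref{eq:RTT}. By (R3) and \eqref{eq:evT} we get $T_{a^+}T_a^{\mathsf{t}}=1$. So $T_a$ is invertible, with inverse $T_{a^-}^{\mathsf{t}}$.

The assignment $T_a\mapsto T_a^{-1}$ defines an anti-homomorphism $\cO(\DD,\DD')\to\cO(\DD',\DD)$. Indeed, the image of \eqref{eq:RTT} is
\[
r_{ab}\,T_b(w)_2^{-1}T_a(z)_1^{-1}=T_a(z)_2^{-1}T_b(w)_1^{-1}\,r'_{ab},
\]
which follows from \eqref{eq:RTT}. The image of \eqref{eq:evT} is $T_aT_{a^-}^{\mathsf{t}}=1$. The antipode axioms hold on the generators, hence everywhere.

By Theorems \ref{t:pres} and \ref{t:Bichon}, $\bF=-\,\square\,\cO(\DD,\DD')$ is a monoidal equivalence from $H(\DD)$-comodules to $H(\DD')$-comodules. It preserves finite length, so it restricts to $\cC(\DD)\to\cC(\DD')$. The matrix $T_a(0)$ of $\cO(\DD,\DD')$ defines a comodule map $L'_a\to\bF(L_a)$. This map is non-zero, since the matrix is invertible over a non-zero algebra. Both sides are simple, so it is an isomorphism.
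\end{proof}

\section{Corollaries of the equivalence $\bF$}\label{s:cor}
In this section we prove the statements \eqref{eq:class} and (E1)--(E3) of the introduction.

\subsection{Classification}
\begin{corollary}\label{c:class}
For $U'_q(\g)$ and $U'_{q'}(\g')$, the categories $\cC^0_\g$ and $\cC^0_{\g'}$ are $\C$-linearly monoidally equivalent if and only if $\Delta_\g\simeq\Delta_{\g'}$. In that case $\cC_\g$ and $\cC_{\g'}$ are also monoidally equivalent.
\end{corollary}
\begin{proof}
Let $\Delta_\g\simeq\Delta_{\g'}$. Theorem \ref{t:main} for $\DD_\cQ$ and $\DD_{\cQ'}$ gives $\cC^0_\g\simeq\cC^0_{\g'}$. Next, take one spectral shift of $\DD_\cQ$ in each component of the graph of fundamental modules. Their union is a strong duality datum $\DD$ with $\cC(\DD)=\cC_\g$. Its type is a disjoint union of continuum many copies of $\Delta_\g$. The same holds for $\g'$, and Theorem \ref{t:main} gives $\cC_\g\simeq\cC_{\g'}$.

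Conversely, let $F\colon\cC^0_\g\to\cC^0_{\g'}$ be a monoidal equivalence. By what we just proved, we may assume that $q,q'$ are transcendental. Let $\DD$ be complete in $\cC^0_\g$. It suffices to show that $F\DD$ is a strong duality datum of the same type. Indeed it is then complete, and Theorem \ref{t:KKOP}(2) applies.

The functor $F$ preserves duals and reality. By Lemma \ref{l:KKKO}, $\dd(FL_a,FL_b)=0$ if and only if $\dd(a,b)=0$. So let $\dd(a,b)=1$, and put $L=FL_a$ and $N=FL_b$. We must show that $\dd(L,N)\le1$.

Write $M^{[2]}=M(z)/z^2M(z)$. The self-extension $L^{[2]}$ of $L$ does not split. Otherwise, taking traces over $\C[z]/(z^2)$ shows that all homogeneous elements of non-zero degree have trace zero on $L$. Then $L_x\simeq L$ for all $x$, contradicting $\du^2L\not\simeq L$. By Corollary \ref{c:proj} for $\beta=a$, the space $\Ext^1(L_a,L_a)$ is one-dimensional and spanned by $L_a^{[2]}$. Hence $F(L_a^{[2]})\simeq L^{[2]}$, and $F(z)$ is a non-zero multiple of $z$.

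Applying $F$ to $r_{ab}$ and $r_{ba}$, we get $z$-linear maps $L^{[2]}\otimes N\rightleftarrows N\otimes L^{[2]}$ with non-zero composite. By partial transposition, $\Hom(L_a\otimes L_b,L_b\otimes L_a)\simeq\Hom(L_b\otimes L_{a^+},L_{a^+}\otimes L_b)$. This space is one-dimensional because $\dd(b,a^+)=0$. The same holds with $a,b$ exchanged. So each of our two maps is a $\C[z]/(z^2)$-multiple of the corresponding $R$-matrix with its pole cleared. Their composite is therefore divisible by $z^{\dd(L,N)}$, which forces $\dd(L,N)\le1$.
\end{proof}

\subsection{Quantum Grothendieck rings}
Let $\g,\g'$ be untwisted with $\Delta_\g=\Delta_{\g'}$, and choose Q-data $\cQ,\cQ'$. Write $L(m)$ for the simple module with dominant monomial $m$, and $L_t(m)\in K_t(\cC^0_\g)$ for its $(q,t)$-character \cite{H}. We use the following results, stated for transcendental $q$; see \cite{KKOP} and \cite[Sections 8 and 10]{FHOO}.

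The Schur--Weyl functor $\mathcal{F}_\cQ$, from modules over the quiver Hecke algebras of type $\Delta_\g$ to $\cC_\cQ$, is exact and monoidal. It sends the one-dimensional module $L(i)$ to $L_i$, and induces a bijection on simple objects up to grading shift. The isomorphism $\Psi$ of \eqref{eq:Psi} is $\Z[t^{\pm1/2}]$-linear, extends \eqref{eq:HO}, and matches the bases $\{L_t(m)\}$. Its specialization $\Psi_1$ at $t=1$ commutes with $\du$ and sends $[\mathcal{F}_\cQ Y]$ to $[\mathcal{F}_{\cQ'}Y]$.

\begin{corollary}\label{c:Psi}
Let $\bF\colon\cC^0_\g\to\cC^0_{\g'}$ be the equivalence attached to $\DD_\cQ$ and $\DD_{\cQ'}$.
\begin{itemize}
\item[(1)] $\bF$ induces $\Psi_1$ on Grothendieck rings.
\item[(2)] $L_t(m)$ specializes at $t=1$ to $[L(m)]$, for all $m$ and all untwisted $\g$.
\item[(3)] $\Psi(L_t(m))=L_t(m')$ if and only if $\bF(L(m))\simeq L(m')$.
\end{itemize}
\end{corollary}
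\begin{proof}
Suppose first that the parameters are transcendental. A non-trivial simple module $Y$ over the quiver Hecke algebra embeds in a convolution product $L(i)\circ Y_1$ with $Y_1$ simple. Then $\mathcal{F}_\cQ Y$ is the socle of $L_i\otimes\mathcal{F}_\cQ Y_1$, by Lemma \ref{l:KKKO}. By induction, $\bF(\mathcal{F}_\cQ Y)\simeq\mathcal{F}_{\cQ'}Y$. So $[\bF]$ and $\Psi_1$ agree on $K(\cC_\cQ)$. Both commute with $\du$, and every fundamental module of $\cC^0_\g$ lies in some $\du^k\cC_\cQ$. This proves (1).

For (2), take $\g'$ simply-laced, where the statement is Nakajima's theorem \cite{Nak}. By (1), $L_t(m)$ specializes to the class of a simple module. Its highest monomial is $m$, so this module is $L(m)$. Statement (3) follows from (1) and (2).

For general $q$ we use the reduction map of Appendix \ref{a:spec}. By Theorem \ref{t:main}, $M(\ba)$ has the same length for $q$ as for a transcendental parameter. Every simple module is a subquotient of some $M(\ba)$, so it stays simple under reduction. Moreover, the socle of $L_i\otimes X$ reduces to a simple submodule of the reduction, hence to its socle. So the argument above applies to $q$ as well.
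\end{proof}

\subsection{Reflections}
\begin{corollary}\label{c:refl}
Let $q$ be transcendental. Any two complete duality data in $\cC^0_\g$, indexed by $\Delta_\g$, are related by a monoidal autoequivalence. In particular, for a complete datum $\DD$ and $i\in J$, there is a monoidal autoequivalence of $\cC^0_\g$ sending $\DD$ to $\mathscr{S}_i\DD$.
\end{corollary}
\begin{proof}
Combine Theorems \ref{t:KKOP} and \ref{t:main}.
\end{proof}

\appendix
\section{Specialization of the quantum parameter}\label{a:spec}
Let $\g$ be untwisted and let $q$ not be a root of unity. We normalize $q$ so that $q_i=q$ for the short simple roots. Let $\mathsf{q}$ be an indeterminate, and let $\mathbb{A}$ be the local ring of $\C[\mathsf{q}]$ at $\mathsf{q}=q$.

For the parameter $\mathsf{q}$, the simple objects of $\cC^0_\g$ are defined over $\C(\mathsf{q})$. The fundamental ones have $\mathbb{A}$-lattices stable under the Chevalley generators \cite{Kas}, hence so do all subquotients of their tensor products. The $q$-characters of fundamental modules do not depend on the parameter \cite{FM}. So the reduction $\overline{V}$ of a fundamental module $V$ is the corresponding fundamental module for $q$. Reduction is compatible with tensor products and duals. It induces an isomorphism of Grothendieck rings which preserves $q$-characters.

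\begin{lemma}
The reduction of $\DD_\cQ$ is a strong duality datum of type $\Delta_\g$, and it generates $\cC^0_\g$ for the parameter $q$. The graph of fundamental modules for $q$ consists of the shifts, by representatives of $\C^\times/q^{2\Z}$, of the reduction of one component for $\mathsf{q}$.
\end{lemma}
\begin{proof}
Let $V,W$ be fundamental modules in $\cC^0_\g$ for $\mathsf{q}$, and let $d(x)$ be the monic denominator of $\Rn_{V,W}(x)$. Its zeros lie in $\mathsf{q}^{2\Z}$; see \cite{FO}. The entries of $d(x)\Rn_{V,W}(x)$ lie in $\mathbb{A}[x^{\pm1}]$. Otherwise the leading term at $\mathsf{q}=q$ would be a non-zero intertwiner killing the product of highest weight vectors, contrary to (U3).

Hence $\Rn_{\overline{V},\overline{W}}$ is the reduction of $\Rn_{V,W}$. Its poles lie in $q^{2\Z}$. Since $q$ is not a root of unity, $\dd(\overline{V},\overline{W})\le\dd(V,W)$. Fundamental modules are real \cite{FM}. If $\dd(V,W)>0$, then $V\otimes W$ is not simple, so neither is $\overline{V}\otimes\overline{W}$. By Lemma \ref{l:KKKO}, $\dd(\overline{V},\overline{W})>0$.

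This proves the statement on the graph, and shows that the values $0$ and $1$ of $\dd$ are preserved. Finally, each $V$ is a subquotient of some $M(\ba)$, so $\overline{V}$ is a subquotient of $\overline{M(\ba)}$.
\end{proof}

\end{document}
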